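\documentclass[10pt]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[margin=1in]{geometry}
\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{definition}{Definition}[section]
\newcommand{\Z}{\mathbb Z}
\newcommand{\R}{\mathbb R}
\newcommand{\T}{\mathbb T}
\newcommand{\p}{\partial}
\newcommand{\bE}{\bar E}
\newcommand{\cF}{\mathcal F}
\newcommand{\cH}{\mathcal H}
\newcommand{\cK}{\mathcal K}
\newcommand{\II}{\mathrm{II}}
\DeclareMathOperator{\dist}{dist}
\DeclareMathOperator{\Leb}{Leb}
\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\RE}{Re}

\begin{document}

\title[Pointwise and stratified regularity of the Lyapunov exponent]{The pointwise and stratified regularity of the Lyapunov exponent for cos-type quasiperiodic Schr\"odinger cocycles with large couplings}
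\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Let the potential be of cos-type and of class $C^r$, $2\le r\le\infty$, let the coupling be large, and let the frequency satisfy $\beta(\alpha)=0$. We compute the pointwise H\"older exponent of the Lyapunov exponent $L$, up to the order $r$, at every energy of the spectrum. It depends only on $L(E)$ and on the resonance strength $\delta(E)$ of the integrated density of states. In particular, $L$ is differentiable where $\delta<L$ and is not differentiable where $\delta>L$. Each exponent in $[\frac12,r)$ occurs on a set of logarithmic dimension one. We also prove that the restriction of $L$ to the spectrum has Whitney regularity $\frac{r-1}2$. This order is optimal, and the formula for the exponent fails whenever $0<\beta(\alpha)<\infty$.
\end{abstract}
\maketitle
\tableofcontents

\section{Introduction}

Let $\T=\R/\Z$. We study the operators
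\[
(H_{\lambda v,\alpha,x}u)_n=u_{n+1}+u_{n-1}+\lambda v(x+n\alpha)u_n
\]
on $\ell^2(\Z)$, with a real potential $v$, an irrational frequency $\alpha$, a phase $x\in\T$ and a coupling $\lambda>0$. Solutions of $Hu=Eu$ are generated by the Schr\"odinger cocycle $(\alpha,\mathsf A)$, whose Lyapunov exponent (LE) is
\[
L(E)=\lim_{n\to\infty}\frac1n\int_\T\log\|\mathsf A(x+(n-1)\alpha)\cdots\mathsf A(x)\|\,dx,\qquad
\mathsf A(x)=\begin{pmatrix}E-\lambda v(x)&-1\\1&0\end{pmatrix}.
\]
We denote the spectrum by $\Sigma$ and the integrated density of states (IDS) by $N$. Off $\Sigma$, the function $L$ is real analytic.

For analytic potentials with positive LE and strongly Diophantine frequencies, H\"older continuity of $L$ is due to Goldstein and Schlag \cite{GS}. For the almost Mathieu operator, the role of the exponent $\frac12$ was established in \cite{Bo,Pu,AJ}. The basic model of finite smoothness is the cos-type class of Sinai \cite{Si}. For this class, with Diophantine $\alpha$ and large $\lambda$, Xu, Ge and Wang \cite{XGW} proved the following:
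\begin{itemize}
\item $L$ is absolutely $\frac12$-H\"older continuous, and $\frac12$ is the exact exponent at gap edges;
\item $L$ is differentiable almost everywhere, and $\Leb\{E\in\Sigma:|L'(E)|>M\}\le CM^{-2}$;
\item every number in $(\frac12,1)$ is the local exponent of $L$ at some energy.
\end{itemize}
Here we determine the exponent at each energy, including the exponents above one. We also find how smooth $L$ is along the spectrum.

\subsection{Main results}

A function $v\in C^2(\T,\R)$ is of \emph{cos-type} if it has exactly two critical points and both are nondegenerate. For $r\notin\Z$, $C^r$ is the usual H\"older class. Put
\[
\beta(\alpha)=\limsup_{|k|\to\infty}\frac{-\log\|k\alpha\|}{|k|},\qquad
\delta(E)=\limsup_{|k|\to\infty}\frac{-\log\|N(E)-k\alpha\|}{|k|},
\]
with the convention $\delta(E)=\infty$ if $N(E)\in\alpha\Z+\Z$. Diophantine frequencies have $\beta(\alpha)=0$.

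\begin{definition}
The pointwise exponent $h_f(E)$ is the supremum of the numbers $\mu$ such that $f(E')-P(E')=O(|E'-E|^\mu)$ as $E'\to E$ for some polynomial $P$.
\end{definition}

\begin{definition}
The logarithmic dimension $\dim_{\log}X$ is the infimum of the numbers $p$ such that $X$ is null for the Hausdorff measure with gauge $(\log\frac1u)^{-p}$. If it is finite, then $X$ has Hausdorff dimension zero.
\end{definition}

\begin{theorem}\label{main}
Let $\beta(\alpha)=0$, and let $v\in C^r$, $2\le r\le\infty$, be of cos-type. There is $\lambda_1(\alpha,v)$ such that for $\lambda>\lambda_1$ we have $L>0$ and the following hold.
\begin{enumerate}
\item For every $E\in\Sigma$ we have $h_L(E)=h_N(E)$ and
\[
\min\{\Phi(E),r\}\le h_L(E)\le\Phi(E),\qquad
\Phi(E)=\begin{cases}\dfrac{L(E)}{\delta(E)},&0\le\delta(E)\le L(E),\\[2ex]
\dfrac{\delta(E)}{2\delta(E)-L(E)},&L(E)\le\delta(E)\le\infty.\end{cases}
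\]
Thus $h_L(E)=\Phi(E)$ whenever $\Phi(E)\le r$, and on all of $\Sigma$ if $v\in C^\infty$. In particular, $L$ and $N$ are differentiable at $E$ if $\delta(E)<L(E)$, and are not if $\delta(E)>L(E)$.
\item For each $h\in[\frac12,r)$, the set $\{h_L=h\}$ has logarithmic dimension one in every open interval that meets $\Sigma$. The same is true of the set where $L$ is not differentiable.
\item For every non-integer $\mu\le\frac{r-1}2$, the function $L|_\Sigma$ extends to a function in $C^\mu(\R)$. If $r=\infty$, it extends to a function in $C^\infty(\R)$.
\item As $M\to\infty$,
\[
\Leb\{E\in\Sigma:|L'(E)|>M\}=\begin{cases}o(M^{-2}),&r=2,\\ O(M^{-2/(3-r)}),&2<r<3,\\0\text{ for large }M,&r>3.\end{cases}
\]
\item $L$ is absolutely continuous, and $\int_\Omega|L'|\le C|\Omega|^{1/2}$ for every Borel set $\Omega$.
\end{enumerate}
\end{theorem}

The proof rests on sharp information about the gaps. For $k\ne0$ write $\{E:N(E)\equiv k\alpha \bmod 1\}=[E_k^-,E_k^+]$ and $G_k=(E_k^-,E_k^+)$. Let $E_0^\pm$ be the two extreme points of $\Sigma$.

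\begin{theorem}\label{gaps}
In the setting of Theorem \ref{main}, there are numbers $\Xi_k\ge1$ with $\log\Xi_k=o(|k|)$ such that
\[
\Xi_k^{-1}\le|G_k|\,e^{|k|L(E_k^\pm)}\le\Xi_k\qquad(k\neq0),
\]
and, for all $k\in\Z$ and $E\in\Sigma$,
\[
\Xi_k^{-1}\sqrt{|E-E_k^-||E-E_k^+|}\le\|N(E)-k\alpha\|\le\Xi_k\sqrt{|E-E_k^-||E-E_k^+|}.
\]
\end{theorem}

The exponents in (3) and (4), and the condition on the frequency, are sharp.

\begin{theorem}\label{sharp}
\begin{enumerate}
\item Let $\beta(\alpha)=0$, let $r>2$ be a non-integer, and let $v(x)=\sin^2\pi x+|\sin\pi x|^r$. For large $\lambda$, $L|_\Sigma$ has no $C^\mu$ extension with $\mu>\frac{r-1}2$. If $r<3$, the measure in Theorem \ref{main}(4) is not $O(M^{-p})$ for any $p>\frac2{3-r}$.
\item Let $0<\beta(\alpha)<\infty$ and let $v$ be any cos-type potential. For large $\lambda$ there is $E\in\Sigma$ with $\delta(E)<L(E)$ and $h_L(E)<1$.
\end{enumerate}
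\end{theorem}

\noindent\textbf{Remark (a):} The case $r=2$ has the same hypothesis on $v$ as \cite{XGW}, and a weaker one on $\alpha$. Parts (1), (2) and (4) then strengthen the last two results of \cite{XGW} listed above. Part (5) is their absolute $\frac12$-H\"older continuity, which we recover as a by-product.

\noindent\textbf{Remark (b):} Letting $r\downarrow2$ in Theorem \ref{sharp}(1) shows that the power $M^{-2}$ cannot be improved in the class $C^2$.

\noindent\textbf{Remark (c):} If $\Phi(E)>r$, we only assert $r\le h_L(E)\le\Phi(E)$. If $\delta(E)=L(E)$, then $h_L(E)=1$, and we do not decide differentiability. The case $\beta(\alpha)=\infty$ is not treated.

\subsection{Remarks on earlier work}

Cos-type potentials have been studied by multiscale analysis in \cite{Si,FSW,FV,CSZ}, and by dynamical methods in \cite{WZ1,WZ2}. The paper \cite{XGW} expresses the exponents lying in $(\frac12,1)$ through the distances to gap edges, and bounds $|G_k|$ between $\lambda^{-C|k|}$ and $\lambda^{-c|k|}$. For Diophantine $\alpha$, Ge, Wang and Xu \cite{GWX} proved that all gaps are open and that $N$ is absolutely continuous. They also identified $N$ with the distance between the two limiting critical points. Theorem \ref{ind}(3) below is a finite-scale form of that identity.

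For the almost Mathieu operator with Diophantine frequency, Ge, You and Zhou \cite{GYZ} found the exact decay rate of the gaps. Li, You and Zhou \cite{LYZ} computed the lower local dimension of the subcritical spectral measures and of $dN$. By Aubry duality, their result gives the branch $\delta/(2\delta-L)$ of our formula for the IDS when $v$ is the cosine. Cao, Li, Wang and Zhou \cite{CLWZ} measured the corresponding level sets on the logarithmic scale. These works use reducibility and duality, which are not available for a general $C^2$ potential. Local dimensions also do not detect the branch $L/\delta$.

Theorem \ref{main}(3) is a finitely differentiable counterpart of Avila's stratified analyticity \cite{Av}. We borrow his idea of complexifying the phase. We combine it with asymptotically holomorphic extensions, which Avila and Krikorian \cite{AK} used for smooth cocycles.

\subsection{The idea for the proof}

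We first run a multiscale induction at a fixed energy. Its main hypothesis is an inequality saying that a sequence $u$ is controlled by $(H-E)u$ and by its values at the critical sites. This inequality survives any enlargement of the critical set. Exponential decay of Green's functions follows from it by counting singular values, so no decay rate has to be carried through the induction.

At each scale the operator reduces, with a superpolynomially small error, to scalar functions or to one $2\times2$ matrix function. In a resonance with label $k$, the off-diagonal entry has size $e^{-|k|L+o(k)}$. This yields Theorem \ref{gaps} and the exponents of $N$. The Hilbert transform carries these exponents over to $L$.

The same reduction shows that, for $E\in\Sigma$, the resolvent at the complex phase $x+iy$ has norm $O(y^{-2})$. Hence $L|_\Sigma$ is a sum of dyadic pieces of amplitude $y^{r-1}$ that are smooth at energy scale $y^2$. This explains the order $\frac{r-1}2$.

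Section 2 states the induction theorem, and Section 3 treats the gaps. Section 4 proves Theorem \ref{main} from a resolvent estimate, which is proved in Section 5. Section 6 proves Theorem \ref{sharp}. The appendix contains the proof of the induction theorem and two auxiliary lemmas.

\subsection{Definitions and notations}

From now on we divide the operator and the energy by $\lambda$, keeping the letters $\Sigma,N,L$. We write
\[
(T(x,E)u)_m=\lambda^{-1}(u_{m+1}+u_{m-1})+(v(x+m\alpha)-E)u_m .
\]
For $S\subset\Z$, $1_S$ is the coordinate projection and $T_S$ is the compression of $T$. For real $t$, $\|t\|=\dist(t,\Z)$, and $\equiv$ is congruence modulo $1$. We put $d_k=d_k(E)=\|N(E)-k\alpha\|$.

We use the following standard facts; see \cite{DF,JM}. The function $N$ is continuous and $\Sigma=\operatorname{supp}dN$. The eigenvalue distribution of $T_\Lambda(x,0)$ tends weakly to $dN$, uniformly in $x$, as the length of the interval $\Lambda$ tends to infinity. Every bounded gap is one of the $G_k$. Finally, the Thouless formula reads
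\[
L(E)=\log\lambda+\int\log|E-E'|\,dN(E').
\]

A letter $C$ in an exponent, as in $\rho^{-C}$, is an absolute constant. We fix an absolute integer $a$ much larger than all these finitely many exponents, and put $A=1000a$. We then take $\rho_*=\rho_*(v)$ small, and finally $\lambda$ large. In Sections 2 and 3, constants depending on $\|v\|_{C^2}$ are absorbed into powers of the small parameters. In Sections 4--6, multiplicative constants $C$ may depend on $\alpha,v,\lambda$.

\section{Preliminaries}

Unless stated otherwise, Sections 2, 3 and 7 assume only $\beta(\alpha)<\infty$. Fix $\bE\in\Sigma$.

\subsection{Some basic lemmas}

We use scales with
\[
\rho_*^A\le\rho_0\le\rho_*,\qquad \rho_n^A\le\rho_{n+1}\le\rho_n^a .
\]
Let $\ell_0=0$, and let $\ell_{n+1}$ be the largest $\ell\ge0$ such that $\|j\alpha\|>4\rho_n$ for $0<|j|\le3\ell$. Put
\[
e_n=\lambda^{-(\ell_n+1)/8},\qquad W_n=[\bE-\rho_n^a,\bE+\rho_n^a].
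\]
Since $\beta(\alpha)<\infty$, we have $\ell_n+1\ge c(\alpha)A^{-1}\log(1/\rho_n)$ for $n\ge1$. So for large $\lambda$,
\begin{equation}\label{scales}
\ell_{n+1}\le\rho_n^{-1},\qquad e_n\le\rho_n^{A^3};\qquad\text{if }\beta(\alpha)=0,\text{ then }\log(1/\rho_n)=o(\ell_n).
\end{equation}
The last relation is uniform over such sequences of scales.

A quantity is \emph{negligible} at step $n$ if it is at most $\rho_n^{-CA}e_n^4$. It is then at most $e_n^3$. For $s\le\rho_0^{10a}$, the step \emph{adapted to} $s$ is the last $n$ with $\rho_n^{10a}\ge s$. It satisfies
\begin{equation}\label{adapt}
\rho_n^a\ge s^{1/10},\qquad e_n\le s^{10}.
\end{equation}

Let $I_n\subset\T$ be a union of at most two arcs of length $2\rho_n$, and let $S_n(x)=\{m:x+m\alpha\in I_n\}$. We call $I_n$ \emph{controlling} if
\begin{equation}\label{control}
\|u\|\le\rho_n^{-3}\big(\|T(x,\bE)u\|+\|1_{S_n(x)}u\|\big)\qquad\text{for all }x\in\T,\ u\in\ell^2(\Z).
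\end{equation}
For an interval $\Lambda\subset\Z$ put $p_n=\#(S_n(x)\cap\Lambda)$. Apply \eqref{control} to vectors in $\ell^2(\Lambda)$ that vanish on $S_n(x)$ and at the two ends of $\Lambda$. This gives
\begin{equation}\label{count}
T_\Lambda(x,\bE)\text{ has at most }p_n+2\text{ eigenvalues of modulus less than }\rho_n^3 .
\end{equation}

\begin{lemma}\label{visits}
Let $q$ be the largest continued fraction denominator of $\alpha$ with $q\le|\Lambda|$. Then
\[
\sum_{j_0\le j<n}(p_j+4)\log\frac1{\rho_{j+1}}\le12\log\frac1{\rho_n}+CA|\Lambda|\Big(\rho_{j_0}^{1/2}+\frac1q\log\frac2{\|q\alpha\|}\Big).
\]
\end{lemma}

\begin{proof}
Any $q$ consecutive points of an orbit are $\frac1{2q}$-separated. Hence $p_j\le4|\Lambda|/q+16|\Lambda|\rho_j$. If $2\rho_j<\|q\alpha\|$, then $p_j\le2$. Now use $\log(1/\rho_{j+1})\le A\log(1/\rho_j)$ and the geometric growth of $\log(1/\rho_j)$.
\end{proof}

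For matrices on $\Z$ define the Banach algebra norm $\|X\|_*=\sum_j\lambda^{|j|/2}\sup_m|X(m,m+j)|$.

\begin{lemma}\label{decay}
Suppose that $I_0,\dots,I_n$ are controlling, $S\supset S_n(x)$ and $E\in W_n$. Then $R_S=(T(x,E)+i1_S)^{-1}$ exists and $\|R_S\|_*\le\rho_n^{-C}$.
\end{lemma}

\begin{proof}
By a Neumann series it suffices to take $E=\bE$. If $f=(T+i1_S)u$, the imaginary part of $\langle f,u\rangle$ gives $\|1_Su\|^2\le\|f\|\|u\|$. Therefore
\begin{equation}\label{absorb}
\|u\|\le\rho_j^{-3}(\|Tu\|+\|1_Su\|)\quad\Longrightarrow\quad\|u\|\le\rho_j^{-7}\|f\|.
\end{equation}
For $j=n$ this applies to every $u$, and likewise to the adjoint. So $R_S$ exists and $\|R_S\|\le\rho_n^{-7}$.

Let $\Lambda=[m,m']$ with $m<m'$, and let $X$ be the compression of $R_S$ to $\Lambda$. We have
\[
|R_S(m,m')|=\lambda^{-(m'-m)}|\det X|.
\]
Indeed, after $i\eta$ is added to $T$, the matrix $X^{-1}$ is a Schur complement. It is thus tridiagonal with off-diagonal entries $\lambda^{-1}$. Apply Cramer's rule and let $\eta\downarrow0$.

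Fix $j<n$. Consider those $f\in\ell^2(\Lambda)$ for which $R_Sf$ vanishes on $S_j(x)\cap\Lambda$ and at $m-1,m,m',m'+1$. For such $f$, the vector $u=Xf$ solves $(T+i1_S)u=f$ on $\Z$ and vanishes on $S_j(x)$. By \eqref{control} and \eqref{absorb}, $\|Xf\|\le\rho_j^{-7}\|f\|$. So at most $p_j+4$ singular values of $X$ exceed $\rho_j^{-7}$. Lemma \ref{visits} now gives
\[
\log|\det X|\le7|\Lambda|\log\frac1{\rho_0}+7\sum_{j<n}(p_j+4)\log\frac1{\rho_{j+1}}\le84\log\frac1{\rho_n}+C(\alpha,v)|\Lambda|.
\]
The constant $C(\alpha,v)$ does not depend on $\lambda$, and the lemma follows for large $\lambda$.
\end{proof}

Derivatives in $(x,E)$ are always taken with $S$ fixed. Since $\p R_S=-R_S(\p T)R_S$ and $\p T$ is diagonal, the same bound holds for the derivatives of order at most two, and for their $E$-derivatives. If $v\in C^\mu$, the $C^\mu$ norm is at most $C_\mu\rho_n^{-C_\mu}$.

The identity $R_S-R_{S'}=iR_S(1_{S'}-1_S)R_{S'}$ gives the following \emph{locality}. Suppose that $S,S'\supset S_n(x)$ agree within distance $\ell$ of a site $m$. Then the $m$-th row of $R_S-R_{S'}$, with its derivatives up to order two, has $\ell^1$ norm at most $\rho_n^{-C}\lambda^{-(\ell+1)/2}$.

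\subsection{The induction theorem for cos-type potentials}

Step $n$ consists of the scale $\rho_n$, a number $\kappa\in[\rho_n^{1/100},\rho_*^{1/100}]$, and one or two \emph{cells} $(J,B)$. Here $J=(c-\rho_n,c+\rho_n)$ is an arc and $B\subset\Z$. There are two types.
\begin{itemize}
\item \textbf{Type I.} There are two cells $(J_\pm,\{0\})$, and their centres satisfy $\|c_+-c_--j\alpha\|>2\rho_n$ for $|j|\le\ell_n$.
\item \textbf{Type $\II^k$}, where $|k|\le\ell_n$. There is one cell $(J,\{0,k\})$.
\end{itemize}
Let $I_n$ be the union of the arcs $J+j\alpha$, $j\in B$, over the cells. By the definition of $\ell_n$, the set $S_n(x)$ is the union of the translates $m+B$ with $x+m\alpha\in J$. These translates are more than $\ell_n$ apart. So for $x\in J$,
\[
S^B:=B\cup\{m:\dist(m,B)>\ell_n\}\supset S_n(x).
\]
Let $\Gamma(x,E)$ be the compression of $R_{S^B}$ to $B$, and put
\[
F=\RE\Gamma^{-1},\qquad D=\det F .
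\]
In Type I we write $F=g_\pm$ on $J_\pm$, and in Type $\II^0$ we write $F=g$. For $k\ne0$ we write $g_-=F(0,0)$, $g_+=F(k,k)$ and $b=F(0,k)$. The matrix $\Gamma^{-1}$ is the Schur complement of $T+i1_{S^B}$ onto $B$. Hence
\begin{equation}\label{bformula}
b=\pm\lambda^{-|k|}\big/\det T_{(0,k)},
\end{equation}
where $(0,k)$ is the set of integers strictly between $0$ and $k$.

\begin{definition}\label{adm}
Step $n$ is \emph{admissible} if $I_0,\dots,I_n$ are controlling and the following hold for $E=\bE$ and $x\in J$.
\begin{enumerate}
\item[(a)] $\|\Gamma^{-1}\|\le2$ and $\|F\|\le\kappa^{10}$. The first and second derivatives of $F$ are at most $\kappa^{-1}$.
\item[(b)] $\pm\p_xg_\pm\ge\kappa$ in Types I and $\II^k$, $k\neq0$. In the latter type also $\|b\|_{C^2}\le\kappa^{10}$. In Type $\II^0$, $|\p_x^2g|\ge\kappa$.
\item[(c)] $|g_\pm(c_\pm)|\le\rho_n^{3/2}$ in Type I. In Type II, $|D(c)|\le\rho_n^3$ and $|\p_xD(c)|\le\rho_n^{3/2}$.
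\end{enumerate}
\end{definition}

As $E$ moves in $W_n$, all these quantities change by at most $\rho_n^{10}$.

\begin{lemma}\label{schur}
Let step $n$ be admissible, $S=S_n(x)$ and $E\in W_n$. Then $\|T_{S^c}^{-1}\|\le\rho_n^{-C}$. Put
\[
\Psi=1_S-T_{S^c}^{-1}1_{S^c}T1_S,\qquad\cF=\Psi^TT\Psi ,
\]
so that $\cF$ is the Schur complement of $T$ onto $S$. Up to errors that are negligible in $C^2$,
\[
\cF=\bigoplus_{x+m\alpha\in J}F(x+m\alpha,E),\qquad\Gamma^{-1}=F+i .
\]
Moreover, $-\p_EF\ge\frac12$ and $\|\Psi\|\le\kappa^{-1}$. If no $F(x,E)$, $x\in J$, has an eigenvalue of modulus at most $2e_n^3$, then $E\notin\Sigma$.
\end{lemma}

\begin{proof}
Let $\mathcal G$ be the compression of $R_S$ to $S$. By decay and locality, it differs negligibly from $\bigoplus\Gamma$. So $\|\mathcal G^{-1}\|\le3$. It follows that $T_{S^c}$ is invertible, its inverse being the compression of $R_S-R_S1_S\mathcal G^{-1}1_SR_S$, and that $\mathcal G^{-1}=\cF+i$. Since $\cF$ is real, both approximations follow. Next, $-\p_E\cF=\Psi^T\Psi\ge1$. Finally, $T$ is invertible whenever $\cF$ is.
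\end{proof}

We now name the zeros, for $E\in W_n$. In Type I, $g_\pm(\cdot,E)$ has a single zero $z_\pm(E)$. We put $\theta_n=z_+-z_-$.

In Type II, (a) and (b) give
\[
\kappa^2\le|\p_x^2D|\le\kappa^{-3},
\]
and $D$ is concave in $x$ if $k\ne0$. Let $x_*(E)$ be the critical point of $D(\cdot,E)$. If $D$ has fewer than two zeros, put $z_\pm=x_*$. Suppose that it has two.
\begin{itemize}
\item If $k=0$, let $z_\pm$ be the zero at which $\pm\p_xg>0$.
\item If $k\ne0$, then $g_+g_-\ge b^2>0$ between the zeros, so $g_\pm$ have a common sign there. Let $z_+$ be the left zero if this sign is positive, and the right zero otherwise. Let $z_-$ be the other zero.
\end{itemize}
In Type II we put
\[
t=z_+-z_-,\qquad d=|t|,\qquad\theta_n=k\alpha+t .
\]
By (c), all the points $z_\pm,x_*$ lie within $\rho_n^{5/4}$ of the centres. For $k\ne0$ and $d>0$, the monotonicity of $g_\pm$ and the concavity of $D$ give
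\begin{equation}\label{split}
|g_\mp(z_\pm)|\ge\kappa d/2,\qquad\pm\p_x(D/g_\mp)(z_\pm)\ge\kappa^3d .
\end{equation}
Since $\bE\in\Sigma$, Lemma \ref{schur} also gives
\begin{equation}\label{touch}
\min_J|D(\cdot,\bE)|\le2e_n^3\qquad\text{in Type II}.
\end{equation}

\begin{theorem}[Induction theorem]\label{ind}
For $\lambda>\lambda_1(\alpha,v)$ and every $\bE\in\Sigma$, there is a sequence of admissible steps with $I_{n+1}\subset I_n$ and with the following properties.
\begin{enumerate}
\item Step $0$ has Type I, or Type $\II^0$ with $\rho_0=\rho_*$ and $\kappa=\rho_*^{1/100}$. A step $n$ of Type $\II^k$ is followed by a step of Type I or of Type $\II^k$. In the latter case $\kappa$ is unchanged, the new centre is $x_*(\bE)$, and $F$ changes at $E=\bE$ by at most $e_n^3$ in $C^2$.
\item If step $m-1$ has Type I and step $m$ has Type $\II^k$, then $|k|>\ell_{m-1}$. At step $m$ we then have $\kappa=\rho_{m-1}$, $\rho_m=\kappa^a$, $|b(c,\bE)|\le e_{m-1}^3$, and $S^B\supset S_{m-1}(x)$ for $x\in J$.
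\item For $E\in W_n$ we have $\|N(E)-\theta_n(E)\|\le e_n$. Under the last hypothesis of Lemma \ref{schur}, $N(E)\equiv\theta_n(E)$ exactly.
\end{enumerate}
\end{theorem}

The proof is given in the appendix.

\begin{corollary}\label{holder}
$N$ and $L$ are H\"older continuous, and $|L-\log\lambda|\le C(\alpha,v)$ on $\Sigma$.
\end{corollary}

\begin{proof}
By \eqref{count}, the $dN$-mass of $(\bE-\rho_n^3,\bE+\rho_n^3)$ is at most $4\rho_n$. So the mass of $(\bE-s,\bE+s)$ is at most $C(\alpha,v)s^{1/(3A)}$. The statements about $L$ follow from the Thouless formula.
\end{proof}

We may therefore assume that $0.99\log\lambda\le L\le1.01\log\lambda$ on $\Sigma$. Positivity off $\Sigma$ is standard.

\section{The resonances and the spectral gaps}

A \emph{run} with label $k$ is a maximal block of consecutive steps of Type $\II^k$. The labels of successive runs increase strictly in modulus.

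For a run with $k\ne0$, let $b_*$ be the value of $|b(c,\bE)|$ at its first step $m$. Then $b_*\le\kappa^{A^3}$. For $k=0$ put $b_*=1$. We write $X\lesssim Y$ if $X\le\kappa^{-C}Y$, and $X\asymp Y$ if $X\lesssim Y\lesssim X$. At step $n$ of the run, put
\[
\phi(t)=\frac{t|t|}{|t|+b_*},\qquad\tilde G=\{E\in W_n:t(E)=0\}.
\]

\begin{lemma}\label{run}
The following hold on $J\times W_n$, with $k\ne0$ in (1) and (2).
\begin{enumerate}
\item $\|T_{(0,k)}^{-1}\|\lesssim1$, $|b|\asymp b_*$ and $|\nabla b|\lesssim b_*$.
\item $|g_\pm(x_*)|\lesssim b_*+d$. If $d>0$, then $|g_\mp(z_\pm)|\asymp b_*+d$.
\item If $d>0$, then $\pm z_\pm'\asymp(b_*+d)/d$. Consequently $\tilde G$ is an interval, possibly empty, and
\begin{equation}\label{phi}
\phi(t(E'))-\phi(t(E))\asymp\big|[E,E']\setminus\tilde G\big|\qquad(E<E').
\end{equation}
\item $|\tilde G|\lesssim b_*$. If $k\ne0$ and both ends of $\tilde G$ are interior to $W_n$, then $|\tilde G|\asymp b_*$.
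\item If $(E-e_n^2,E+e_n^2)\subset\tilde G$, then $E\notin\Sigma$ and $N(E)\equiv k\alpha$.
\end{enumerate}
\end{lemma}

\begin{proof}
(1) At step $m$ we have $S^B\supset S_{m-1}(x)$, so $\|R_{S^B}\|\lesssim1$ by Lemma \ref{decay} at step $m-1$. Since $\Gamma^{-1}$ is bounded, the compression of $T+i1_{S^B}$ to $\Z\setminus B$ has an inverse of norm $\lesssim1$. The matrix $T_{(0,k)}$ is a direct summand of this compression. Now \eqref{bformula} and $|k|\le\kappa^{-1}$ give $|\nabla\log|b||\lesssim1$. The domain has diameter $O(\kappa^a)$, and the later domains are contained in it.

(2) At $x_*$ we have $g_+g_-=b^2+D\lesssim b_*^2+d^2$ and $g_-\p_xg_++g_+\p_xg_-=2b\,\p_xb$. Multiplying the last identity by $g_\pm$ and using Definition \ref{adm}(b) gives $g_\pm^2\lesssim b_*^2+d^2$. The same bound then holds at $z_\pm$. There we also have $g_+g_-=b^2$ and \eqref{split}, so
\[
|g_\mp(z_\pm)|\gtrsim\max\{d,\ b_*^2/(b_*+d)\}\gtrsim b_*+d .
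\]

(3) Let $k\ne0$. At a zero of $D$, let $w$ be a unit vector in the kernel of $F$. Then $\p_ED=\tr F\cdot\langle\p_EF\,w,w\rangle$. So $\p_ED$ has the sign of $-\tr F$, and $|\p_ED|\asymp b_*+d$. For $k=0$ we have $-\p_ED\asymp1$. In both cases $|\p_xD(z_\pm)|\asymp d$. This gives the size of $z_\pm'$, and the signs follow from the labelling of the zeros. Finally, $t$ is continuous and $\phi'(t)$ is comparable to $|t|/(|t|+b_*)$.

(4) We may assume $k\ne0$. Let $E<E'$ lie in $\tilde G$, with critical points $x,x'$. If $x'\le x$, then $g_+(x',E')\le g_+(x,E)-\frac12(E'-E)$. If $x'\ge x$, the same holds for $g_-$. By (2), $E'-E\lesssim b_*$.

If $E,E'$ are the two ends and are interior to $W_n$, then $x,x'$ are double zeros of $D$. By (2), $g_\pm(x,E)\asymp b_*$ and $-g_\pm(x',E')\asymp b_*$. By monotonicity in $x$, one of $g_\pm(x',E)$ is $\gtrsim b_*$. Hence $E'-E\gtrsim b_*$.

(5) Since $\p_ED\ne0$ at every zero of $D$, there are no zeros for energies interior to $\tilde G$. The eigenvalues of $F$ decrease in $E$ at a rate of at least $\frac12$. So at $E$ they have modulus at least $e_n^2/2$. Apply Lemma \ref{schur} and Theorem \ref{ind}(3).
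\end{proof}

\begin{proposition}\label{edge}
Let $\bE\in\Sigma$ and $N(\bE)\equiv k\alpha$. Then the steps with $\ell_n\ge|k|$ form a run with label $k$. If $k\neq0$, then $|G_k|\asymp b_*$. For $0<s\le\kappa^{A^2}$, and with the sign pointing away from the gap that ends at $\bE$,
\[
|N(\bE\pm s)-N(\bE)|\asymp\sqrt{s(s+b_*)} .
\]
\end{proposition}

\begin{proof}
Let $\ell_n\ge|k|$. By Theorem \ref{ind}(3), Type I would give $\|c_+-c_--k\alpha\|<\rho_n$. Type $\II^{k'}$ with $k'\ne k$ would give $\|(k-k')\alpha\|<\rho_n$. Both are impossible, which proves the first claim.

Let $k\ne0$, and take the step adapted to $b_*$. It belongs to the run. Since $|t(\bE)|\le e_n$, \eqref{phi} gives $\dist(\bE,\tilde G)\lesssim e_n$. By \eqref{adapt} and Lemma \ref{run}(4), $\tilde G$ is interior to $W_n$ and $|\tilde G|\asymp b_*$. Lemma \ref{run}(5) gives $|G_k|\gtrsim b_*$. At distance $b_*$ from $\tilde G$ we have $|t|\gtrsim b_*$, and so $N\not\equiv k\alpha$ there. Thus $|G_k|\asymp b_*$.

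Suppose now that the gap lies to the left of $\bE$, and take the step adapted to $s$. We claim that $|\tilde G\cap[\bE,\bE+s]|\le s/2$. Otherwise $b_*\gtrsim s$, so the gap contains $(\bE-s^2,\bE)$. On that interval $|t|\le e_n\le s^{10}$. By \eqref{phi}, $\tilde G$ then contains $[\bE-s^2/2,\bE+s/2]$, and Lemma \ref{run}(5) contradicts $\bE\in\Sigma$.

The claim and \eqref{phi} give $\phi(t(\bE+s))\asymp s$, that is, $t(\bE+s)\asymp\sqrt{s(s+b_*)}$. The error $e_n$ in Theorem \ref{ind}(3) is much smaller than this.
\end{proof}

\begin{lemma}\label{coupling}
Let $\beta(\alpha)=0$. Uniformly over $\bE\in\Sigma$ and over its runs,
\[
\log(1/\kappa)=o(|k|),\qquad\log b_*=-|k|L(\bE)+o(|k|).
\]
\end{lemma}

\begin{proof}
The first relation follows from $\kappa=\rho_{m-1}$, $\ell_{m-1}<|k|\le\kappa^{-1}$ and \eqref{scales}. Let $\epsilon_i$ be the eigenvalues of $T_{(0,k)}(c,\bE)$. Fix $j_0$ and put $\eta=\rho_{j_0}^3$. By uniform weak convergence,
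\begin{equation}\label{trunc}
\sum_i\log\max\{|\epsilon_i|,\eta\}=|k|\int\log\max\{|E-\bE|,\eta\}\,dN(E)+o(|k|).
\end{equation}
By Corollary \ref{holder}, the integral tends uniformly to $L(\bE)-\log\lambda$ as $j_0\to\infty$. All $|\epsilon_i|$ exceed $\rho_m^3$ by Lemma \ref{run}(1). So \eqref{count} and Lemma \ref{visits} give
\[
\sum_i\log^+\frac\eta{|\epsilon_i|}\le3\sum_{j_0\le j<m}(p_j+2)\log\frac1{\rho_{j+1}}\le CA\rho_{j_0}^{1/2}|k|+o(|k|).
\]
Let $j_0\to\infty$ and use \eqref{bformula}.
\end{proof}

\begin{proof}[Proof of Theorem \ref{gaps}]
Apply Proposition \ref{edge} and Lemma \ref{coupling} with $\bE=E_k^\pm$. This gives the first estimate, and the second one within distance $\kappa^{A^2}=e^{-o(k)}$ of $E_k^\pm$. At larger distances both sides are $e^{o(k)}$. This follows from the monotonicity of $N$ and from $\|k\alpha\|\ge e^{-o(k)}$ for $k\ne0$.
\end{proof}

\section{The proof of the main theorem based on a resolvent estimate}

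In Sections 4 and 5 we assume $\beta(\alpha)=0$.

\subsection{A sharp resolvent estimate at complex phases}

Fix $\chi\in C_c^\infty(\R)$ equal to $1$ near $0$. For $y>0$ put
\[
V(x,y)=\sum_j\hat v(j)\chi(jy)e^{2\pi ij(x+iy)},\qquad w_y=(\p_y-i\p_x)V .
\]
The function $V(\cdot,y)$ is the convolution of $v$ with a rescaled Schwartz kernel that sends each polynomial $P(x)$ to $P(x+iy)$. Similarly, $yw_y$ is the convolution of $v$ with a rescaled Schwartz kernel that annihilates polynomials. By Taylor's formula, uniformly in $x$,
\begin{equation}\label{ext}
V=v+iyv'-\tfrac12y^2v''+o(y^2),\qquad w_y=o(y),\qquad w_y=O(y^{r-1})\quad(r<\infty).
\end{equation}
Let $T_y$ be $T$ with $v$ replaced by $V(\cdot,y)$.

The bounded measurable covariant families $X(x)$ form a finite von Neumann algebra with trace $\tau(X)=\int_\T X(x)(0,0)\,dx$. Put $\|X\|_p=\tau(|X|^p)^{1/p}$. We use H\"older's inequality and the min-max principle for this trace \cite{FaK}. We also use the formula $\p\,\tau(\log|X|)=\RE\tau(X^{-1}\p X)$ for invertible $X$ \cite{FK}.

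\begin{lemma}\label{key}
There is $y_0>0$ such that, for $E\in\Sigma$ and $0<y\le y_0$, $T_y$ is invertible and
\[
\|T_y^{-1}\|\le\frac C{y^2},\qquad\|T_y^{-1}\|_1\le\frac Cy,\qquad
\|T_y^{-1}\|_2^2\le\frac C{y^{3/2}}+C\sum_{k\in\Z}\frac{\lambda^{-3|k|/2}}{y\,(d_k(E)+y)^2}.
\]
\end{lemma}

This lemma is proved in Section 5. It is needed only for parts (3)--(5).

\subsection{The pointwise exponent}

By Lemma \ref{hilbert}, $h_L=h_N$. So we compute $h_N(\bE)$. If some $d_k(\bE)$ vanishes, Proposition \ref{edge} gives $h_N(\bE)=\frac12$. Assume from now on that all $d_k=d_k(\bE)$ are positive. Write $\delta,L,\Phi$ for the values at $\bE$.

\smallskip\noindent\textbf{The upper bound.} We may assume $\delta>0$. Let $k$ run along a sequence realizing $\delta$, and put $\Delta_k=\dist(\bE,G_k)$. By Theorem \ref{gaps} and the continuity of the LE,
\[
|G_k|=e^{-(L+o(1))|k|},\qquad d_k^2=e^{o(k)}\Delta_k(\Delta_k+|G_k|).
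\]

If $\delta>L$, then $\Delta_k=d_k^2e^{(L+o(1))|k|}$, so $\log d_k/\log\Delta_k\to\Phi<1$. Since $N$ changes by at least $d_k$ between $\bE$ and $G_k$, we get $h_N(\bE)\le\Phi$.

If $\delta\le L$, then both $\Delta_k$ and $d_k$ equal $e^{-(\delta+o(1))|k|}$. Suppose that $N-P=O(|E-\bE|^\mu)$ for a polynomial $P$ and some $\mu>1$. Then $P'(\bE)\ne0$, since otherwise $d_k=O(\Delta_k^{\min\{\mu,2\}})$. As $N$ is constant on $G_k$, it follows that $|G_k|\le C(\Delta_k+|G_k|)^\mu$. Hence $\mu\le L/\delta$.

\smallskip\noindent\textbf{The lower bound.} Let $\mu\le r$ be finite, with $\mu=\frac12$ or $\frac12<\mu<\Phi$. By Lemma \ref{coupling} and the definition of $\delta$, all runs of $\bE$ satisfy
\begin{equation}\label{weak}
b_*^\mu\le Cd_k^{2\mu-1}\quad\text{if }\mu\le1,\qquad\qquad b_*\le Cd_k^\mu\quad\text{if }\mu>1,
\end{equation}
with a single constant $C$. By \eqref{scales}, we can choose $n=n(s)\to\infty$ as $s\to0$ so that
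\begin{equation}\label{slow}
\rho_n=s^{o(1)},\qquad e_n=O(s^M)\ \text{ for every }M .
\end{equation}
Write $X\lessapprox Y$ if $X\le s^{-o(1)}Y$. By Theorem \ref{ind}(3) and Lemma \ref{hilbert}(1), it suffices to approximate $\theta_n$ on $[\bE-s,\bE+s]$ by a polynomial of degree at most $\mu$, with an error $\lessapprox s^\mu$.

In Type I, the implicit function theorem gives $\|\theta_n\|_{C^\mu}\lessapprox1$, and we are done. Let the type be $\II^k$. Every run is finite because $d_k>0$, so $k\ne0$ for small $s$. Also $d(\bE)=d_k+O(e_n)$. There are three cases.

\emph{Case 1: $\mu\le1$.} Put $\Delta=\phi(d_k)$. We have $(\phi^{-1})'(u)\le C(1+\sqrt{b_*/|u|})$. So \eqref{phi} gives
\[
|t(E)-t(\bE)|\lessapprox s+s\sqrt{b_*/(\Delta+s)}\qquad(|E-\bE|\le s).
\]
If $b_*\le d_k$, then $b_*\le2\Delta$, and the right side is $O(s)$. Otherwise $\Delta\ge d_k^2/(2b_*)$, and \eqref{weak} gives $\sqrt{b_*}\le C\Delta^{\mu-1/2}$. The right side is then $O(s^\mu)$.

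\emph{Case 2: $\mu>1$ and $d_k\le\rho_n^{-a}s$.} By \eqref{weak} and \eqref{phi}, $b_*\lessapprox s^\mu$ and $d(E)\lessapprox s$. By Lemma \ref{run}(2), the functions $g_\pm(\cdot,E)$ have zeros $\xi_\pm(E)\in J$, and $\|\xi_\pm\|_{C^\mu}\lessapprox1$. The same lemma gives $|g_\pm(z_\pm)|\lesssim b_*$. This is immediate if $d=0$, and follows from $g_+g_-=b^2$ if $d>0$. Hence $|t-(\xi_+-\xi_-)|\lesssim b_*\lessapprox s^\mu$, as required.

\emph{Case 3: $\mu>1$ and $d_k>\rho_n^{-a}s$.} Since $b_*\le Cd_k$, Lemma \ref{run}(3) shows that $d(E)\asymp d_k$ and $|z_\pm'|\lesssim1$ for $|E-\bE|\le s$. So the curve $(z_\pm(E),E)$ lies in a square of side $\lesssim s$, on which $|g_\mp|\gtrsim d_k$.

By \eqref{bformula} and Lemma \ref{run}(1), $\|b\|_{C^\mu}\lessapprox b_*$. On the square we therefore have
\[
\|D/g_\mp\|_{C^\mu}=\|g_\pm-b^2/g_\mp\|_{C^\mu}\lessapprox1+b_*^2d_k^{-1-\mu}\lessapprox1 .
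\]
Along the curve, $D/g_\mp$ vanishes and $|\p_x(D/g_\mp)|=|\p_xD|/|g_\mp|\gtrsim1$. The implicit function theorem gives $\|z_\pm\|_{C^\mu}\lessapprox1$.

This proves part (1).

\subsection{The level sets}

If $h_L(E)<r$, or if $L$ is not differentiable at $E$, then $\delta(E)>0$. By Theorem \ref{gaps}, such an $E$ is a gap edge, or for some $\eta>0$ it lies within $e^{-\eta|k|}$ of $\{E_k^-,E_k^+\}$ for infinitely many $k$. Since $\sum_{k\geq 1}k^{-p}<\infty$ for $p>1$, these energies form a set of logarithmic dimension at most one.

Given $h\in[\frac12,r)$, let $p\in(0,\infty]$ be the value of $\delta/L$ for which $\Phi=h$. Apply Lemma \ref{cantor} with
\[
\delta_k=\min\{pL(E_k^-),\log k\},\qquad\eta=\min\{p,1\}\min_\Sigma L,
\]
in an arc contained in the $N$-image of the given interval. For $\theta\in Y$, the energy $E=N^{-1}(\theta)$ is the limit of the $E_{k_i}^-$. Hence $\delta(E)=pL(E)$ and $h_L(E)=h$. Since $N$ is H\"older continuous, $\dim_{\log}N^{-1}(Y)\ge\dim_{\log}Y\ge1$. The level sets with $h<1$ consist of points of non-differentiability. This proves part (2).

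\subsection{The regularity along the spectrum}

Put $\mathcal L(E,y)=\log\lambda+\tau(\log|T_y|)$, and let $E\in\Sigma$. By the min-max principle and Corollary \ref{holder}, $\tau(1_{[0,s]}(|T_y|))\le C(s+y)^c$ for some $c>0$. By Lemma \ref{key}, this trace vanishes for $s<y^2/C$. So it is at most $Cs^{c/2}$, uniformly in $y$. Since $T_y\to T$ in norm, we conclude that $\mathcal L(E,y)\to L(E)$ as $y\to0$.

Next,
\[
\p_y\mathcal L=\RE(i\omega)+\psi_y(E),\qquad\omega=\tau(T_y^{-1}\p_xT_y),\qquad\psi_y(E)=\RE\tau(w_yT_y^{-1}).
\]
By cyclicity of the trace, $\p_y\omega=\tau(\p_x(T_y^{-1}\p_yT_y))=0$. So $\omega$ equals its value at $y_0$. Therefore
\begin{equation}\label{repr}
L(E)=\mathcal A(E)-\int_0^{y_0}\psi_y(E)\,dy\qquad(E\in\Sigma),
\end{equation}
where $\mathcal A=\mathcal L(\cdot,y_0)-y_0\RE(i\omega(\cdot,y_0))$ is real analytic near $\Sigma$.

The first two bounds of Lemma \ref{key} persist in a $cy^2$-neighbourhood of $\Sigma$. There, for finite $r$,
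\[
|\p_E^j\psi_y|\le j!\,\|w_y\|_\infty\|T_y^{-1}\|^j\|T_y^{-1}\|_1\le C_jy^{r-2-2j}.
\]
Multiply $\psi_y$ by a cutoff at scale $y^2$ that equals $1$ on $\Sigma$. The product $f_y$ obeys the same bounds on $\R$. Let $f=\int_0^{y_0}f_y\,dy$.

Suppose that $\mu=\frac{r-1}2\notin\Z$, and let $j=\lfloor\mu\rfloor$. For $|E-E'|=s\le y_0^2$,
\[
|f^{(j)}(E)-f^{(j)}(E')|\le C\int_0^{\sqrt s}y^{r-2-2j}dy+Cs\int_{\sqrt s}^{y_0}y^{r-4-2j}dy\le Cs^{\mu-j}.
\]
The other values of $\mu$ follow by lowering $r$. The function $f$ does not depend on $r$, so it is $C^\infty$ if $v$ is. This proves part (3).

\subsection{The distribution of the derivative}

The case $r>3$ of part (4) follows from part (3), since $\Sigma$ has no isolated points. Let $2\le r<3$. By \eqref{repr} and the resolvent identity, for $E,E'\in\Sigma$,
\[
|L(E)-L(E')|\le|E-E'|\,(U(E)+U(E')),\qquad U(E)=C+\int_0^{y_0}\|w_y\|_\infty\|T_y(E)^{-1}\|_2^2\,dy .
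\]
Hence $|L'|\le2M$ almost everywhere on $\{U\le M\}$. By Lemma \ref{key},
\[
U(E)\le C+C\sum_k\lambda^{-3|k|/2}u(d_k(E)),\qquad u(d)=\int_0^{y_0}\frac{\|w_y\|_\infty\,dy}{y(d+y)^2}.
\]
By \eqref{ext}, $u(d)=O(d^{r-3})$, and $u(d)=o(d^{-1})$ as $d\to0$.

If $M\ge1$ and $U(E)>C'M$ with $C'$ large, then $u(d_k(E))>M\lambda^{|k|}$ for some $k$. This gives
\[
d_k(E)^2\le C\lambda^{-2|k|}M^{-2/(3-r)},
\]
and for $r=2$ the constant $C$ may be replaced by $o(1)$ as $M\to\infty$. By Theorem \ref{gaps}, $E$ lies within $C\lambda^{3|k|/2}d_k(E)^2$ of $\{E_k^-,E_k^+\}$. Summing over $k$ proves part (4).

For part (5), let $E\in G_k$ be at distance $s$ from $\Sigma$. By Theorem \ref{gaps}, the $dN$-mass within distance $u$ of $G_k$ is at most $C\Xi_k\sqrt{u(u+|G_k|)}$. So
\[
|L'(E)|\le\int\frac{dN(E')}{|E-E'|}\le C\Xi_k\Big(\sqrt{|G_k|/s}+\log\frac Cs\Big)\le C\Xi_k|G_k|^{1/4}s^{-1/2}.
\]
In the two unbounded gaps we get $|L'|\le Cs^{-1/2}$ in the same way. Since $\sum_k\Xi_k^2|G_k|^{1/2}<\infty$, these bounds and part (4) give $\Leb\{|L'|>M\}\le CM^{-2}$ on $\R$. Hence $\int_\Omega|L'|\le C|\Omega|^{1/2}$.

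The set of non-differentiability has Hausdorff dimension zero, and $L$ is H\"older continuous. So $L$ maps this set to a null set. It follows that $|L(E)-L(E')|\le|L([E,E'])|\le\int_E^{E'}|L'|$, which completes the proof of Theorem \ref{main}.\qed

\section{The proof of Lemma \ref{key}}

By \eqref{ext} and a Neumann series, it suffices to treat the potential $v+\zeta v'+\frac12\zeta^2v''$ with $\zeta=iy$. Take $\bE=E$ and the step $n$ adapted to $y$. Then $\rho_n^{-C}\le y^{-1/10}$ and $e_n\le y^{10}$.

The objects $T_{S^c}^{-1},\Psi,\cF$ of Lemma \ref{schur} are holomorphic in $|\zeta|\le\rho_n^a$. Their second-order Taylor polynomials in $\zeta$ are those of the real functions of $x+\zeta$. At $\zeta=iy$ we therefore have $\|T_{S^c}^{-1}\|\le y^{-1/10}$, $\|\Psi\|\lesssim1$, and
\[
\cF=\bigoplus F_y+O(y^{5/2}),\qquad F_y=F+iy\p_xF-\tfrac12y^2\p_x^2F .
\]
We show below that $\|F_y^{-1}\|\lesssim y^{-2}$. Then $\cF$ is invertible and $T_y^{-1}=T_{S^c}^{-1}+\Psi\cF^{-1}\Psi^T$. So it is enough to bound $\kappa^{-C}\|F_y^{-1}\|$ in $L^\infty$, $L^1$ and $L^2$ of the arcs.

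In Type I, Definition \ref{adm} gives $|F_y|\gtrsim|x-z_\pm|+y$ on $J_\pm$. Since $\kappa^{-C}\le y^{-1/10}$, all three bounds follow.

In Type $\II^k$ we have $\det F_y=Q+O(\kappa^{-C}y^3)$, where $Q=D+iy\p_xD-\frac12y^2\p_x^2D$. Put $u=|x-x_*|$, and change the sign of $D$ if necessary so that it is concave. If $u\ge\kappa^4(d+y)$, then
\[
|\operatorname{Im}Q|\ge\kappa^2yu\gtrsim y(u+d+y).
\]
Otherwise, using \eqref{touch},
\[
\RE Q\ge\tfrac18\kappa^2d^2-2e_n^3-\kappa^{-3}u^2+\tfrac12\kappa^2y^2\gtrsim(d+y)^2 .
\]
In both cases $|Q|\gtrsim y(u+d+y)$. It follows that $|x-z_+||x-z_-|\lesssim|D|\lesssim|Q|+y^2\lesssim|Q|$. Thus
\[
|\det F_y|\gtrsim\Pi:=(|x-z_+|+y)(|x-z_-|+y).
\]
By Lemma \ref{run}(2), the adjugate of $F_y$ has norm $\lesssim b_*+d+u+y$. This also holds for $k=0$, where $b_*=1$. Therefore
\[
\|F_y^{-1}\|\lesssim\frac1{\dist(x,\{z_+,z_-\})+y}+\frac{b_*}\Pi .
\]
The first term is handled as in Type I. For the second,
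\[
\frac1\Pi\le\frac1{y^2},\qquad\int\frac{dx}\Pi\le\frac Cy,\qquad\int\frac{dx}{\Pi^2}\le\frac C{y(d+y)^2}.
\]
By Lemma \ref{coupling}, $\kappa^{-C}b_*\le C$ and $\kappa^{-C}b_*^2\le C\lambda^{-3|k|/2}$. Finally, $d=d_k(E)+O(y^{10})$. This proves the lemma.\qed

\section{The proof of Theorem \ref{sharp}}

\subsection{The order of smoothness}

The given potential is even, of cos-type, of class $C^r$, and smooth away from $0$. Put $\mu=\frac{r-1}2$ and $\bE=\min\Sigma$. By Proposition \ref{edge}, every step has Type $\II^0$. The reflection $m\mapsto-m$ shows that $g$ is even in $x$, so every centre is $0$.

Choose $n=n(s)$ as in \eqref{slow}. The difference $g-v$ depends only on the potential at the sites $m\ne0$. For $|x|\le\rho_n^a$, freezing the potential at the sites $|m|>\ell_n$ at its value for $x=0$ changes $g$ negligibly. At the remaining sites $m\neq0$ we have $\|x+m\alpha\|\ge\rho_n$. Hence
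\[
g(x,\bE+u)=|\sin\pi x|^r+\tilde g(x,u)+O(e_n),
\]
where $\tilde g$ is smooth and even in $x$, and each of its derivatives is $\lessapprox1$. By \eqref{touch} and $d(\bE)\le e_n$, we may take $\tilde g(0,0)=0$. Thus $\tilde g=px^2-p'u+\cdots$. By Theorem \ref{ind}(1), the coefficients $p,p'$ are within $e_n$ of positive limits that do not depend on $s$.

For $0\le u\le s$, the positive zero of $\tilde g$ is $z^0=\sqrt u\,f_s(u)$. Here $f_s$ is smooth, its derivatives are $\lessapprox1$, and $f_s(0)=\sqrt{p'/p}$. Adding $|\sin\pi x|^r$ moves this zero by
\[
-\frac{\pi^r}{2p}(z^0)^{r-1}+O(s^{\mu+\eta})
\]
for some $\eta>0$. By Theorem \ref{ind}(3),
\[
N(\bE+u)=\sqrt u\,Q_s(u)-c\,u^\mu+O(s^{\mu+\eta})\qquad(0\le u\le s),
\]
where $Q_s$ is a polynomial of bounded degree and $c>0$ is independent of $s$. Comparing $Q_s$ with $Q_{s/2}$ as in Lemma \ref{hilbert}(1), and decreasing $\eta$, we get one polynomial $Q$ such that
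\[
N(\bE+u)=\sqrt u\,Q(u)-cu^\mu+O(u^{\mu+\eta})\qquad(u\ge0).
\]
Also $N=0$ to the left of $\bE$.

For non-integer $\gamma>0$, the transform $\cH$ of Lemma \ref{hilbert}, applied to a cutoff of $u_+^\gamma$, equals $\pi\cot(\pi\gamma)u^\gamma$ for small $u>0$, up to a function smooth across $0$. The cotangent vanishes when $\gamma\in\frac12+\Z$. So Lemma \ref{hilbert} gives a polynomial $P$ with
\begin{equation}\label{expansion}
L(\bE+u)=P(u)-c\pi\cot(\pi\mu)\,u^\mu+O(u^{\mu+\eta/2})\qquad(u\downarrow0).
\end{equation}
Here $2\mu\notin\Z$, and $\bE$ is an accumulation point of $\Sigma$. Hence $L|_\Sigma$ has no extension of a class higher than $C^\mu$.

Let $r<3$, so that $\mu<1$. Gaps meeting $[\bE,\bE+u]$ have $\|k\alpha\|\le C\sqrt u$, so their labels satisfy $|k|/\log(1/u)\to\infty$. By Theorems \ref{gaps} and \ref{main}(5), they contribute $O(u)$ to $\int_{\bE}^{\bE+u}|L'|$. A bound $O(M^{-p})$ in Theorem \ref{main}(4) would then give $|L(\bE+u)-L(\bE)|\le Cu^{1-1/p}$. By \eqref{expansion}, this forces $p\le\frac2{3-r}$.

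\subsection{The condition on the frequency}

Write $\beta=\beta(\alpha)\in(0,\infty)$. Take $q$ and $k\in\cK_q$ as in Lemma \ref{cantor}, so that $k=q^2+O(q)$. Let $\bE=E_k^\pm$, and let $m$ be the first step of the run in Proposition \ref{edge}.

Since $\ell_{m-1}<k$, some $0<j\le3k$ has $\|j\alpha\|\le4\rho_{m-2}$. As $3k$ is smaller than the denominator following $q$, this gives $4\rho_{m-2}\ge\|q\alpha\|$. Since $q\le\ell_m$, we also have $\kappa<\|q\alpha\|$. Thus
\[
\kappa<\|q\alpha\|,\qquad\log(1/\rho_m)\le CA^2\beta q=o(k).
\]

Work at step $m$, with $x=c$ and $E=\bE$. Let $u$ be the column of $R_{S^B}$ with index $0$, truncated to $[-q/3,q/3]$. By Lemma \ref{schur}, $u_0=-i+O(\kappa^{10})$. So, for large $\lambda$,
\[
\|Tu\|\le C\kappa^{10}+\rho_m^{-C}\lambda^{-q/6}\le\|q\alpha\|.
\]
The translates of $u$ by $q,2q,\dots,(q-1)q$ have well separated supports in $(0,k)$. Each translation changes the potential by $O(q\|q\alpha\|)$. Therefore $T_{(0,k)}$ has at least $q-1$ eigenvalues of modulus at most $e^{-(\beta-o(1))q}$. Together with \eqref{bformula} and \eqref{trunc}, this gives
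\[
b_*\ge e^{-(L(\bE)-\beta+o(1))k}.
\]

Apply Lemma \ref{cantor} with $\delta_k=L(E_k^-)-\beta/2$ and $\eta=\frac12\log\lambda$. For $\theta\in Y$, the energy $E=N^{-1}(\theta)$ has $\delta(E)=L(E)-\beta/2$. Along $k=k_i$, Proposition \ref{edge} gives
\[
\dist(E,G_k)\le e^{o(k)}d_k(E)^2/b_*\le e^{-(L(E)-o(1))k}.
\]
Hence $h_L(E)=h_N(E)\le1-\beta/(2L(E))<1$.\qed

\section{Appendix}

\subsection{The proof of Theorem \ref{ind}}

Until the last paragraph of this proof we take $E=\bE$.

\smallskip\noindent\textbf{Step 0.} Suppose that $v-\bE$ has two zeros more than $\rho_*^2$ apart. Take Type I with $\rho_0=\rho_*^{1000}$ and $\kappa=\rho_*^{10}$, and let $c_\pm$ be the zero at which $\pm v'>0$.

Otherwise $\bE$ is within $O(\rho_*^4)+2/\lambda$ of a critical value of $v$. Take Type $\II^0$ with $\rho_0=\rho_*$ and $\kappa=\rho_*^{1/100}$, centred at the corresponding critical point.

In both cases $|v-\bE|\ge c(v)\rho_0^2$ off $I_0$, so $I_0$ is controlling for large $\lambda$. Also $\Gamma^{-1}=v-E+i+O(\lambda^{-1})$ in $C^2$. Thus step $0$ is admissible, with a factor $2$ to spare in the bounds that involve $\kappa$.

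\smallskip\noindent\textbf{The definition of step $n+1$.} Put $\rho=\rho_n$ and $\hat\rho=\rho^a$. Primes refer to step $n+1$. On each new arc we also define a predicted matrix $F^\circ$. There are four cases.
\begin{enumerate}
\item[(i)] Step $n$ has Type I, and $\|z_+-z_--k\alpha\|\le\hat\rho^2$ for some $|k|\le\ell_{n+1}$. Take Type $\II^k$ with
\[
c'=z_-,\qquad\rho'=\hat\rho,\qquad\kappa'=\rho,\qquad F^\circ=\operatorname{diag}(g_-(x),g_+(x+k\alpha)).
\]
\item[(ii)] Step $n$ has Type I, and there is no such $k$. Take Type I with
\[
c'_\pm=z_\pm,\qquad\rho'=\hat\rho^3,\qquad\kappa'=\rho,\qquad F^\circ=g_\pm .
\]
\item[(iii)] Step $n$ has Type $\II^k$, and $d\le\hat\rho^2$. Take Type $\II^k$ with
\[
c'=x_*,\qquad\rho'=\hat\rho,\qquad\kappa'=\kappa,\qquad F^\circ=F .
\]
\item[(iv)] Step $n$ has Type $\II^k$, and $d>\hat\rho^2$. Take Type I with
\[
c'_-=z_-,\qquad c'_+=z_++k\alpha,\qquad\rho'=\hat\rho^{1000},\qquad\kappa'=\hat\rho^{10}.
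\]
If $k\ne0$, put $F^\circ=D/g_+$ on $J'_-$ and $F^\circ=(D/g_-)(\cdot-k\alpha)$ on $J'_+$. If $k=0$, put $F^\circ=g$.
\end{enumerate}
In all cases $I_{n+1}\subset I_n$.

In case (i), the separation at step $n$ forces $|k|>\ell_n$. Let $x\in J'$ and let $j\in S_n(x)$ be within $\ell_{n+1}$ of $\{0,k\}$. Then $\|j\alpha\|<2\rho$ or $\|(j-k)\alpha\|<2\rho$, and so $j\in\{0,k\}$. This gives the inclusion in part (2) of the theorem.

In case (iv), the new centres are separated as required. Indeed, $d>2\rho'$, and $\|(k-j)\alpha\|>4\rho$ for $j\ne k$, $|j|\le\ell_{n+1}$.

\smallskip\noindent\textbf{$I_{n+1}$ is controlling.} For each old cell, each $x\in J$ and each $u\in\mathbb C^B$,
\begin{equation}\label{block}
|u|\le\rho^{-C}\rho'^{-2}\big(|F(x)u|+|1_{S_{n+1}(x)}u|\big).
\end{equation}
If $B\subset S_{n+1}(x)$, this is trivial. If $B\cap S_{n+1}(x)=\emptyset$, it follows from $|\det F|\ge\kappa^2\rho'^2/4$. The remaining possibility is case (iv) with $k\ne0$ and $|x-z_\pm|<\rho'$. Then one coordinate of $u$ lies in $S_{n+1}(x)$, and the other is recovered from $Fu$ by \eqref{split}.

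Sum \eqref{block} over the blocks of $S=S_n(x)$, and replace $\bigoplus F$ by $\cF$, absorbing the negligible error. Now use $\cF1_Su=\Psi^TTu$ and \eqref{control} at step $n$. We obtain
\[
\|u\|\le\rho^{-C}\rho'^{-2}(\|Tu\|+\|1_{S_{n+1}(x)}u\|).
\]
Since $\rho^{-C}\le\rho'^{-1}$, the set $I_{n+1}$ is controlling. In particular, Lemma \ref{decay} is available at step $n+1$.

\smallskip\noindent\textbf{Step $n+1$ is admissible.} We claim that, up to an error negligible at step $n$ in $C^2$,
\begin{equation}\label{predict}
\Gamma'=(F^\circ+i)^{-1}.
\end{equation}
In cases (i)--(iii), and in case (iv) with $k=0$, the old and new absorbing sets agree within distance $\ell_n$ of each site concerned. Both contain $S_{n+1}(x)$. So \eqref{predict} follows from locality and Lemma \ref{schur}. In case (i), the off-diagonal entry is negligible because $|k|>\ell_n$.

In case (iv) with $k\ne0$ and $x\in J'_-$, compare the new absorbing set with $S^B\setminus\{k\}$, which also contains $S_{n+1}(x)$. The compression of $R_{S^B\setminus\{k\}}$ to $B$ is $(\Gamma^{-1}-i1_{\{k\}})^{-1}$. Up to a negligible error, its $(0,0)$ entry is $(g_-+i-b^2/g_+)^{-1}$. This is \eqref{predict}. The arc $J'_+$ is symmetric.

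It follows that $\|\Gamma'^{-1}\|\le2$ and that $F'-F^\circ$ is negligible. It remains to check Definition \ref{adm} for $F^\circ$.
\begin{itemize}
\item In cases (i) and (ii), the entries of $F^\circ$ are $O(\rho'/\kappa)$ on the new arcs, and $\kappa'\le\kappa^{100}$. So (a) and (b) hold with a factor $2$ to spare. In case (ii), $F^\circ(c'_\pm)=0$. In case (i), $\det F^\circ(c')=0$ and $|\p_x\det F^\circ(c')|\le\kappa^{-2}\hat\rho^2$. This gives (c).
\item In case (iii), (a) and (b) held with a factor $2$ to spare at the first step $m$ of the run. The later changes total at most $\sum_{j\ge m}e_j^3\ll\kappa^{10}$. Also $\p_xD(x_*)=0$, and $|D(x_*)|\le\kappa^{-3}\hat\rho^4+2e_n^3$ by \eqref{touch}. This gives (c).
\item In case (iv), $F^\circ$ vanishes at the new centres. By \eqref{split} (or by Definition \ref{adm}(b) if $k=0$), its $C^2$ norm on the new arcs is at most $\hat\rho^{-7}$, and $\pm\p_xF^\circ\ge\hat\rho^3$ on $J'_\pm$. This gives (a)--(c).
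\end{itemize}
Parts (1) and (2) of the theorem follow from this construction.

\smallskip\noindent\textbf{The formula for the IDS.} Let $\nu(X)$ be the number of negative eigenvalues of a symmetric matrix $X$. Let $\nu_n$ be the limit of $|\Lambda|^{-1}\nu(T_{\Lambda\setminus S_n(x)})$ over long intervals $\Lambda$. Its existence is part of the induction below.

By the description of the zeros, for $E\in W_n$,
\[
\sum_{\text{cells}}\int_J\nu(F)\,dx=\begin{cases}2\rho_n+(z_+-c_+)-(z_--c_-)&\text{in Type I},\\2\sigma\rho_n+t&\text{in Type II}.\end{cases}
\]
Here $\sigma=1$ if $D$ is concave and $\sigma=0$ if it is convex. We claim that
\begin{equation}\label{nu}
\nu_n\equiv c_+-c_--2\rho_n\quad\text{in Type I},\qquad\nu_n\equiv k\alpha-2\sigma\rho_n\quad\text{in Type II}.
\end{equation}
Equivalently, $\nu_n+\sum\int_J\nu(F)\equiv\theta_n$.

At step $0$, $\nu_0=|\{v<\bE\}\setminus I_0|$, and \eqref{nu} holds. For the inductive step, take $\Lambda$ to be the interval strictly between two points of $S_n(x)$, chosen so that no block is cut. Inertia is additive under Schur complements. So $\nu_{n+1}-\nu_n$ is the density of negative eigenvalues of $\cF$ compressed to $S_n\setminus S_{n+1}$. By \eqref{block}, the corresponding compression of $\bigoplus F$ has an inverse of norm at most $\rho'^{-3}$. So it has the same inertia.

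On the new arcs, $F^\circ$ is the Schur complement of the old blocks onto the retained sites. By equidistribution,
\[
\nu_{n+1}+\sum\int_{J'}\nu(F^\circ)\,dx=\nu_n+\sum\int_J\nu(F)\,dx\equiv\theta_n(\bE).
\]
The sum on the left equals $2\rho'$ in cases (ii) and (iv). It equals $2\sigma\rho'+t$ in case (iii), and is congruent to $2\rho'+z_+-z_--k\alpha$ in case (i). In each case we obtain \eqref{nu} at step $n+1$.

Finally, let $E\in W_n$. Since $T_{S^c}$ is invertible throughout $W_n$, the density $\nu_n$ does not depend on $E$. So $N(E)-\nu_n$ is the density of negative eigenvalues of $\cF$. By Lemma \ref{schur}, it differs from $\sum\int_J\nu(F)$ by at most twice the measure of the set where $F$ has an eigenvalue of modulus at most $e_n^3$. On that set $|D|\le e_n^3$, so its measure is at most $\rho_n^{-C}e_n^{3/2}$. This proves part (3).\qed

\subsection{Two auxiliary lemmas}

The first lemma is classical; compare \cite{Ja}. Put $\cH f(E)=\mathrm{p.v.}\int\frac{f(u)}{E-u}\,du$.

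\begin{lemma}\label{hilbert}
\begin{enumerate}
\item Suppose that for all small $s$ there is a polynomial $P_s$ of bounded degree with $|f-P_s|\le s^{\mu-o(1)}$ on $[\bE-s,\bE+s]$. Then $h_f(\bE)\ge\mu$.
\item If $f$ is H\"older continuous with compact support, then $h_{\cH f}\ge h_f$ everywhere.
\item Near $\Sigma$, $L$ differs by a smooth function from $\cH(\chi N)$, where $\chi$ is a cutoff equal to $1$ near the convex hull of $\Sigma$. Moreover, $h_L=h_N$.
\end{enumerate}
\end{lemma}

\begin{proof}
Take $\bE=0$.

(1) Let $\mu'<\mu$ be a non-integer. The $j$-th coefficients of $P_s$ and $P_{s/2}$ differ by $O(s^{\mu'-j})$. Along dyadic $s$ they therefore converge, with this rate, if $j<\mu'$. They are $O(s^{\mu'-j})$ if $j>\mu'$. The limits define the required polynomial.

(2) After subtracting a smooth function, we may assume that $|f(u)|\le C|u|^\mu$. Write $f=f_1+f_2$ using a smooth cutoff, with $f_1$ supported in $[-3s,3s]$ and $f_2=0$ on $[-2s,2s]$. Then
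\[
|f_1(u)-f_1(E)|\le C\min\{s^\mu,s^{-1}|u-E|^c\}
\]
for some $c>0$. So $\cH f_1=O(s^\mu\log\frac1s)$ on $[-s,s]$. For an integer $j>\mu$, the $j$-th derivative of $\cH f_2$ is $O(s^{\mu-j})$ on that interval. Apply (1).

(3) The first claim follows by integrating by parts in the Thouless formula. The second follows from (2), Corollary \ref{holder} and $\cH^2=-\pi^2$.
\end{proof}

The second lemma constructs points with prescribed resonances; see \cite{CLWZ} for related results with a constant rate. If $\beta=\beta(\alpha)=0$, let $q$ run over the continued fraction denominators, and put $\cK_q=\Z\cap(q/3,2q/3)$. If $\beta>0$, let $q$ run over a sequence of denominators with $\|q\alpha\|=e^{-(\beta+o(1))q}$, and put $\cK_q=q^2+(\Z\cap(q/3,2q/3))$.

\begin{lemma}\label{cantor}
Let $\eta>8\beta$, and let $\eta\le\delta_k\le\log k$ for large $k$. Every arc contains a nonempty compact set $Y$, disjoint from $\alpha\Z$, with the following property. Each $\theta\in Y$ has a sequence $k_i\to\infty$ in $\bigcup_q\cK_q$ such that
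\[
1\le e^{\delta_{k_i}k_i}\|\theta-k_i\alpha\|\le2,
\]
while $\|\theta-j\alpha\|\ge e^{-\eta|j|}$ for all other $j$ of large modulus. If $\beta=0$, then $\dim_{\log}Y\ge1$.
\end{lemma}

\begin{proof}
For large $q$, $k\in\cK_q$, $j\ne k$ and $|j|\ge\sqrt q$, we have
\begin{equation}\label{apart}
\|(k-j)\alpha\|\ge2e^{-\eta|j|}.
\end{equation}
Indeed, the left side is at least $\frac1{3q}$ if $|j|\le q/4$. It is at least $\|q\alpha\|$ if $\beta>0$ and $|j|\le q^3$. In the remaining cases $|k-j|\le4|j|$.

Let $B_j$ be the open arc with centre $j\alpha$ and radius $e^{-\eta|j|}$. For an arc $J$ put $j(J)=\frac2\eta\log\frac1{|J|}$. Start from a small arc $J_0$. We construct generations of labelled closed arcs $J$ that avoid $B_j$ for $j(J_0)<|j|\le j(J)$, except when $j$ is the label of $J$ or of an ancestor.

Given $J$, take $q$ very large. Keep those $k\in\cK_q$ for which $k\alpha$ lies in the middle half of $J$ and outside the doubled arcs $2B_j$, $j(J)<|j|<\sqrt q$. The points $k\alpha$ are equidistributed and $\frac1{2q}$-separated. The doubled arcs remove at most $2\sqrt q+C_\eta q|J|^2$ of them. So at least $q|J|/10$ remain.

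The child with label $k$ is $[k\alpha+u_k,k\alpha+2u_k]$, where $u_k=e^{-\delta_kk}$. It avoids $B_j$ for $j(J)<|j|<\sqrt q$, since $2u_k<e^{-\eta\sqrt q}$. For $j\ne k$ with $\sqrt q\le|j|\le2\delta_kk/\eta$, we have \eqref{apart}, and also
\[
\|(k-j)\alpha\|\ge e^{-(\beta+o(1))3\delta_kk/\eta}\ge4u_k .
\]
So the child avoids these $B_j$ as well.

Let $Y$ be the limit set. Its points have the stated approximation properties. They do not lie in $\alpha\Z$, because $\delta_k\ge\eta>\beta$.

Let $\beta=0$, and divide the mass of each arc equally among its children. A child has mass at most $10/(q|J|)$, while $\log(1/u_k)\le q\log q$. So, with $q$ large enough at each stage, every arc $J$ of generation $i$ has mass at most $(\log\frac1{|J|})^{-1+1/i}$.

Fix $p<1$ and put $\psi(u)=(\log\frac1u)^{-p}$. Let $U$ be a short arc of length $u$ whose interior meets $Y$. Let $J$ be the last arc that is the only one of its generation to meet $U$. Then $U$ meets at least two children of $J$, and hence at most $Cqu$ of them. Its mass is therefore at most
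\[
C\psi(|J|)\min\{1,u/|J|\}\le C\psi(u).
\]
The mass distribution principle gives $\dim_{\log}Y\ge p$.
\end{proof}

\end{document}
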